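\documentclass[conference]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Two-Sided Bounds for Entropic Optimal Transport from Any Product Measure, and Talagrand's Convex Hull Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constants, the largest expected inner product between a random vector of given law and a sample from an arbitrary product measure, over all couplings with bounded mutual information. It is the sum of a truncated rate-distortion integral and a first-moment term that accounts for rare symbols. The constants do not depend on tails, symmetry, or alphabet size. As consequences, we characterize convex domination by a product measure, and we compare negatively correlated bits with independent bits for every convex function. We also determine how much is lost by bounds that use only linear functionals. In particular, Talagrand's convex hull problem for positive selector processes has a negative answer, and the best constant in dimension $n$ is of order $\ln n/\ln\ln n$.
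\end{abstract}

\section{Introduction}
How strongly can a random vector $Z$ of prescribed law be correlated with a given source of noise? For a standard Gaussian vector $Y$, Liu \cite{liu2026} showed that the supremum of $\E\ip{Y}{Z}$ over couplings with $I(Y;Z)\le R$ equals, up to universal constants,
\begin{align}
\int_0^\infty R\wedge\inf_U\Big\{I(U;Z)+\frac{\E\|Z-U\|_2^2}{\alpha^2}\Big\}\,d\alpha .
\label{e_gauss}
\end{align}
The case $R=\infty$ \cite{liu2025} is a fixed-law form of the majorizing measure theorem \cite{tal87}. It also yields the domination of sub-Gaussian vectors by Gaussian ones in the convex order \cite{vh}. Fixed-law theorems have since been proved for random signs \cite{lz} and for independent variables with log-concave tails \cite{hww}.

These sources of noise all have light tails. They do not include the general sums $\sum_i z(X_i)$ of statistics and combinatorics, whose suprema may be governed by a few rare symbols. Talagrand \cite[Chapter~13]{book} asked whether the Gaussian picture nevertheless persists in the basic case of positive selector processes. In that picture, every supremum is explained by a union bound over linear functionals, followed by taking a convex hull.

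This paper treats all product measures.
\begin{itemize}
\item Theorem~\ref{thm1} extends \eqref{e_gauss}, for every $R$. The integral acquires a capped distortion, and one further term appears.
\item Theorem~\ref{thm2} characterizes convex domination by a product measure through two conditions: a scalar Bernstein bound and a first-moment bound.
\item Theorems~\ref{thm3} and~\ref{thm4} answer Talagrand's question negatively and find the exact order of the loss.
\end{itemize}

\emph{Related work.} Our proofs use two deep results, the Bernoulli theorem \cite{bl} in the form of Liu and Zadik \cite{lz}, and the selector theorem of Park and Pham \cite{pp}. We do not reprove them. The latter settles a different problem from the same chapter of \cite{book}. To our knowledge the convex hull problem had remained open; see \cite{lat} for its analogue for canonical processes.

The closest precursor of Theorem~\ref{thm1} is the decomposition theorem of Bednorz and Martynek \cite{bm}, \cite[Chapter~11]{book}. It splits a symmetrized supremum into a chaining part and a part without cancellation. We borrow from it the stopped chain and the averaging of a random distortion by Jensen's inequality. The lifting argument comes from \cite{liu2025,vh} and the random codebook from \cite{liu2026}. We do not symmetrize, since that can change the answer by an unbounded factor. Instead we use a monotonicity property of entropic optimal couplings. The main new tool for Theorems~\ref{thm3} and~\ref{thm4} is a sequential rounding procedure (Lemma~\ref{lem_round}).

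\section{Preliminaries}
\emph{Notation.} The letters $c,C$ and the symbols $\lesssim$, $\asymp$ refer to positive universal constants, and $\wedge$ is the minimum. Logarithms are natural. Random vectors and random sets take finitely many values. A set is identified with its indicator vector, and $v(B):=\sum_{x\in B}v_x$. Inequalities between vectors, and the operations $z_+$, $z_-$, $|z|$, are coordinatewise.

\subsection{Transport from a Product Measure}
Let $\Omega$ be the disjoint union of finite \emph{blocks} $\Omega_1,\dots,\Omega_n$. Let $P=P_1\times\dots\times P_n$, with $\pi_x:=P_i(x)>0$ for $x\in\Omega_i$. We view a sample $X\sim P$ as the subset $\{X_1,\dots,X_n\}$ of $\Omega$. Then for $z\in\R^\Omega$,
\begin{align*}
\ip{X-\pi}{z}=\sum_{i=1}^n\big(z_{X_i}-\E z_{X_i}\big).
\end{align*}
This covers empirical processes, selector processes, and canonical processes with arbitrary independent coordinates, all on finite alphabets of any size. For a finitely supported law $\mu$ on $\R^\Omega$ and $R\in[0,\infty]$, put
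\begin{align*}
{\sf w}(P,\mu,R):=\sup_{\substack{X\sim P,\ Z\sim\mu\\ I(X;Z)\le R}}\E\ip{X-\pi}{Z},
\end{align*}
abbreviated ${\sf w}(R)$.

Let $\Delta$ be the set of $v\in\R_+^\Omega$ with $v(\Omega_i)=1$ for all $i$. Call $z$ \emph{centered} if $\E z_{X_i}=0$ for all $i$, and call $\mu$ centered if it is carried by such vectors. Centering $z$ does not change $\ip{v-\pi}{z}$ for $v\in\Delta$, so it costs no generality.

Write $\|h\|_\pi^2:=\sum_x\pi_xh_x^2$. For $A\ge1$, a random vector $Y$ in $\R^\Omega$ is \emph{$A$-Bernstein} if
\begin{align}
\ln\E e^{\ip{h}{Y}}\le A\|h\|_\pi^2\quad\text{whenever }\|h\|_\infty\le1 .
\label{e_bern}
\end{align}
This forces $\E Y=0$. The vector $X-\pi$ is $1$-Bernstein, because $e^u-1-u\le u^2$ for $|u|\le1$.

\subsection{Rate-Distortion Chains}
For $Z\sim\mu$ and $\alpha>0$, define
\begin{align*}
d_\alpha(z)&:=\sum_{x\in\Omega}\pi_x\big(1\wedge z_x^2/\alpha^2\big),\\
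\phi(\alpha)&:=\inf_U\{I(U;Z)+\E d_\alpha(Z-U)\},\\
{\sf r}(R)&:=\int_0^\infty R\wedge\phi(\alpha)\,d\alpha .
\end{align*}
Suppose that $R>0$ and that $\mu$ is not a point mass. Then $0<{\sf r}(R)<\infty$. Put $\alpha_k:=2^{-k}$.

\begin{definition}\label{def_chain}
An \emph{$R$-chain} is a sequence of random vectors $U_{k_0}=0,U_{k_0+1},\dots,U_{k_1}=Z$, conditionally independent given $Z$, such that $\|Z\|_\infty\le\alpha_{k_0}$ and
\begin{align}
\sum_{k=k_0}^{k_1}\alpha_kH_k\le3\,{\sf r}(R).
\label{e_chain}
\end{align}
Here $H_k:=I(U_k;Z)+\E d_{\alpha_k}(Z-U_k)$ for $k<k_1$, and $H_{k_1}:=R\wedge H(Z)$.

For $k>k_0$, let $D_k$ equal $U_k-U_{k-1}$ at those coordinates where $|U_j-U_{j-1}|\le3\alpha_j$ for all $k_0<j\le k$, and $0$ elsewhere. The \emph{residual} of the chain is
\begin{align*}
F:=Z-\E\Big[\sum_kD_k\,\Big|\,Z\Big].
\end{align*}
\end{definition}

Chains exist. Since $\phi$ is nonincreasing, $\sum_k\alpha_k(R\wedge\phi(\alpha_k))\le2{\sf r}(R)$. Let $k_1$ be the least integer with $\phi(\alpha_{k_1})>R$, or a large integer if there is none. Then take $k_0$ very negative and the intermediate $U_k$ nearly optimal for $\phi(\alpha_k)$.

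\subsection{Spread Sets}
The following notion is adapted from \cite{tal10}.

\begin{definition}
A random set $S\subseteq\Omega$ is \emph{spread} if it has at most one point in each block and
\begin{align*}
\PP[J\subseteq S]\le\prod_{x\in J}\pi_x\quad\text{for all }J\subseteq\Omega .
\end{align*}
\end{definition}

The sample $X$ is spread. Subsets and mixtures of spread sets are spread. Given a residual $F$, define the \emph{jump term}
\begin{align*}
{\sf j}(R):=\sup\{\E\ip{S}{F_+}\colon S\text{ spread},\ I(S;Z)\le R\}.
\end{align*}
No independence is required of $S$.

\subsection{The Bernoulli and Selector Theorems}
\begin{lemma}[\cite{lz}]\label{lem_lz}
Let $\nu$ be a finitely supported law on $\R^n$, and let $\varepsilon$ be uniform on $\{-1,1\}^n$. The maximum of $\E\ip{\varepsilon}{Y}$ over couplings with $Y\sim\nu$ is at least
\begin{align*}
c\int_0^\infty\inf\Big\{I(Y;\hat Y)+\E\sum_i1\wedge\frac{(Y_i-\hat Y_i)^2}{\alpha^2}\Big\}d\alpha ,
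\end{align*}
where the infimum is over couplings of $\nu$ with itself.
\end{lemma}

\begin{lemma}[\cite{pp}]\label{lem_pp}
There is a universal $L$ with the following property. Let $f\not\equiv0$ be a maximum of finitely many linear forms with nonnegative coefficients, defined on the subsets of a finite set. Let $W_p$ contain each point independently with probability $p\in(0,1)$. Then there is a family $\mathcal G$ with $\sum_{J\in\mathcal G}p^{|J|}\le1/2$ such that every $W$ with $f(W)\ge L\,\E f(W_p)$ contains a member of $\mathcal G$.
\end{lemma}

\section{Main Results}
\begin{theorem}\label{thm1}
Let $P$ be any product measure as above, let $\mu$ be centered and not a point mass, and let $R\in(0,\infty]$. For the residual of any $R$-chain,
\begin{align}
{\sf w}(P,\mu,R)\asymp\int_0^\infty R\wedge\phi(\alpha)\,d\alpha+{\sf j}(R).
\label{e_main}
\end{align}
\end{theorem}

If $\pi_x\ge p$ for all $x$, then Lemma~\ref{lem_res} below gives ${\sf j}(R)\lesssim{\sf r}(R)/p$. For random signs the jump term therefore disappears, and \eqref{e_main} is the exact counterpart of \eqref{e_gauss}. In general the jump term is needed. Take one block with uniform probabilities $p$, and let $Z$ be the centered indicator of a uniform symbol. Then ${\sf w}(\infty)=1-p$, while ${\sf r}(\infty)\le2p$.

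The next theorem describes, up to a constant, which conditional marginals an independent sample can have.

\begin{theorem}\label{thm2}
Call a random vector $V\in\Delta$ \emph{$A$-admissible} if $V-\pi$ is $A$-Bernstein and $V\le A\,\E[S|V]$ for some spread set $S$ coupled with $V$.
\begin{enumerate}
\item If $\E[X|V]=V$ for some coupling with $X\sim P$, then $V$ is $1$-admissible.
\item If $V$ is $A$-admissible, then there is a coupling with $X\sim P$ such that
\begin{align}
\E[X-\pi\,|\,V]=\frac cA\,(V-\pi).
\label{e_mart}
\end{align}
\end{enumerate}
\end{theorem}

This transfers vector-valued inequalities from independent samples to dependent ones.

\begin{corollary}\label{cor}
Let $\Phi$ be any real-valued convex function.
\begin{enumerate}
\item Let $Y=\{Y_1,\dots,Y_n\}$, with $Y_i\in\Omega_i$ arbitrarily dependent. Suppose that $Y-\pi$ is $A$-Bernstein and that $\PP[J\subseteq Y]\le\prod_{x\in J}(A\pi_x)$ for all $J$. Then for all vector-valued $f_i$ with $\E f_i(X_i)=0$,
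\begin{align*}
\E\,\Phi\Big(\frac cA\sum_if_i(Y_i)\Big)\le\E\,\Phi\Big(\sum_if_i(X_i)\Big).
\end{align*}
\item Let $\eta\in\{0,1\}^n$ have mean $(p_i)$. Suppose that for all $J\subseteq[n]$, $\E\prod_J\eta_i\le\prod_Jp_i$ and $\E\prod_J(1-\eta_i)\le\prod_J(1-p_i)$. If $\eta^*$ consists of independent bits with the same means, then
\begin{align*}
\E\,\Phi\big(c(\eta-\E\eta)\big)\le\E\,\Phi(\eta^*-\E\eta).
\end{align*}
\end{enumerate}
\end{corollary}

The hypothesis of part 2 is the usual one for scalar Chernoff bounds \cite{ps}, and it is weaker than negative association. Comparison for real-valued sums of negatively associated variables is due to Shao \cite{shao}. Matrix Chernoff bounds were proved in \cite{ks} under the much stronger strongly Rayleigh property. Here one may take $\Phi(y)=\operatorname{tr}\exp(\sum_iy_iM_i)$ with Hermitian $M_i$, or any norm.

In the Gaussian case, domination of the Laplace transform already implies convex domination up to a constant. For general product measures it does not. Put $\kappa(N):=\ln N/\ln\ln N$ for $N\ge16$.

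\begin{theorem}\label{thm3}
Suppose that $|\Omega|\le N$ and $\pi_x\ge1/N$ for all $x$. If $V\in\Delta$ satisfies
\begin{align}
\E e^{\ip{h}{V}}\le\E e^{\ip{h}{X}}\quad\text{for all }h\in\R^\Omega,
\label{e_lap}
\end{align}
then some coupling has $\E[X-\pi|V]=\frac{c}{\kappa(N)}(V-\pi)$. The order $1/\kappa(N)$ is optimal.
\end{theorem}

Consequently, no upper bound on ${\sf w}$ that is valid for all $V$ satisfying \eqref{e_lap} can be reversed with a universal constant. This includes every bound obtained by chaining with Chernoff estimates.

We now state Talagrand's problem. Let $\delta\in\{0,1\}^n$ have independent coordinates of mean $p\in(0,1)$. For finite $T\subset\R_+^n$, put ${\sf e}(T):=\E\max_{t\in T}\ip{t}{\delta}$. Write $T\preceq T'$ if every $t\in T$ lies coordinatewise below a point of the closed convex hull of $T'$. Let ${\sf u}(T)$ be the infimum of all $u>0$ for which some countable $T'\subset\R^n_+$ satisfies
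\begin{align}
T\preceq T',\qquad\sum_{s\in T'}\E\big(\ip{s}{\delta}-u\big)_+\le u .
\label{e_hull}
\end{align}
The union bound gives ${\sf e}(T)\le2{\sf u}(T)$. The problem is whether ${\sf u}(T)\lesssim{\sf e}(T)$.

\begin{theorem}\label{thm4}
For $n\ge16$,
\begin{align*}
\sup_{p,\ T\colon{\sf e}(T)>0}\frac{{\sf u}(T)}{{\sf e}(T)}\asymp\frac{\ln n}{\ln\ln n}.
\end{align*}
The lower bound holds already for sets $T\subseteq\{0,1\}^n$.
\end{theorem}

\section{Proof of Main Results}

\subsection{Proof of Theorem~\ref{thm1}}
Let $X^\circ$ be obtained from $X$ by deleting each point independently with probability $1/2$. The vector $X^\circ-\pi/2$ is $1$-Bernstein. Given a coupling of $X^\circ$ with a centered $Z$, we can fill the empty blocks with fresh samples. The result has law $P$, and the fresh points contribute zero in expectation. Hence
\begin{align}
\E\ip{X^\circ-\pi/2}{Z}\le{\sf w}(R)\quad\text{if }I(X^\circ;Z)\le R .
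\label{e_fill}
\end{align}

\begin{lemma}\label{lem_res}
The residual of an $R$-chain satisfies $\E\ip{\pi}{|F|}\lesssim{\sf r}(R)$. Moreover, if $Y$ is $A$-Bernstein and $I(Y;Z)\le R$, then $|\E\ip{Y}{Z-F}|\lesssim A\,{\sf r}(R)$.
\end{lemma}

\begin{proof}
Consider one coordinate. If $|Z-U_k|\le\alpha_k$ there for all $k$, then no increment is dropped and $\sum_kD_k=Z$. Otherwise let $\sigma>k_0$ be the first index at which this fails. The increments before $\sigma$ are kept, so
\begin{align*}
\Big|Z-\sum_kD_k\Big|\le\alpha_{\sigma-1}+\sum_{k\ge\sigma}3\alpha_k\le8\alpha_\sigma .
\end{align*}
Thus $\E\ip{\pi}{|F|}\le8\sum_k\alpha_k\E d_{\alpha_k}(Z-U_k)\le24\,{\sf r}(R)$.

For the second claim, generate the chain conditionally independently of $Y$ given $Z$. Put $h_k:=D_k/(3\alpha_k)$. Coordinatewise,
\begin{align*}
|h_k|\le1\wedge\max\Big\{\frac{|Z-U_k|}{\alpha_k},\frac{|Z-U_{k-1}|}{\alpha_{k-1}}\Big\},
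\end{align*}
so $\E\|h_k\|_\pi^2\le H_k+H_{k-1}$. The vector $h_k$ is a function of $(U_j)_{j\le k}$, and $I(Y;(U_j)_{j\le k})\le\sum_{j\le k}H_j$. For $k<k_1$ this follows from conditional independence. For $k=k_1$ it follows from $I(Y;Z)\le H_{k_1}$. The Donsker--Varadhan inequality and \eqref{e_bern}, applied to $\pm h_k$, give
\begin{align*}
|\E\ip{Y}{h_k}|\le\sum_{j\le k}H_j+A(H_k+H_{k-1}).
\end{align*}
Multiply by $3\alpha_k$, sum over $k$, and use \eqref{e_chain}.
\end{proof}

\begin{lemma}\label{lem_rd}
For centered $\mu$, we have ${\sf r}(R)\lesssim{\sf w}(R)$.
\end{lemma}

\begin{proof}
With $Z'\sim\mu$, put
\begin{align*}
\ell_\alpha(z):=-\ln\E e^{-d_\alpha(z-Z')/2},\qquad\psi_\mu(\alpha):=\E\ell_\alpha(Z).
\end{align*}
For the channel $P_{U|Z}(u|z)\propto\mu(u)e^{-d_\alpha(z-u)/2}$,
\begin{align*}
\psi_\mu(\alpha)=\E D(P_{U|Z}\|\mu)+\tfrac12\E d_\alpha(Z-U)\ge\tfrac12\phi(\alpha).
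\end{align*}
We first prove
\begin{align}
{\sf w}(P,\mu,\infty)\gtrsim\int_0^\infty\psi_\mu(\alpha)\,d\alpha .
\label{e_psi}
\end{align}
Take $X$ independent of $Z$. Given $X$, couple uniform signs $\varepsilon$ optimally with $(Z_{X_i})_{i\le n}$, and keep $X_i$ when $\varepsilon_i=1$. Since $\varepsilon$ is independent of $X$, this produces $X^\circ$, and
\begin{align*}
\E\ip{X^\circ-\pi/2}{Z}=\tfrac12\E\sum_i\varepsilon_iZ_{X_i}.
\end{align*}
Apply Lemma~\ref{lem_lz} conditionally on $X$. By the Gibbs variational principle, its integrand is at least
\begin{align*}
-\E_Z\ln\E_{Z'}\exp\Big(-\sum_i1\wedge\frac{(Z_{X_i}-Z'_{X_i})^2}{\alpha^2}\Big).
\end{align*}
Average over $X$, and move this average inside the logarithm by Jensen's inequality. The $X_i$ are independent and $e^{-u}\le1-u/2$ on $[0,1]$, so the result is at least $\psi_\mu(\alpha)$. Together with \eqref{e_fill}, this proves \eqref{e_psi} and the case $R=\infty$.

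For $R<\infty$, let $\mathcal A$ be a list of $M=\lfloor e^{kR}\rfloor$ independent codewords of law $\mu^{\otimes k}$, and let $\mu_{\mathcal A}$ be its empirical law. Given $\mathcal A$, couple $\mathbf X\sim P^{\otimes k}$ optimally with $\mathbf Z\sim\mu_{\mathcal A}$. Unconditionally $\mathbf Z\sim\mu^{\otimes k}$, and $\mathbf X$ is independent of $\mathcal A$. Therefore
\begin{align*}
\sum_{j\le k}I(\mathbf X_j;\mathbf Z_j)\le I(\mathbf X;\mathbf Z)\le I(\mathbf X;\mathbf Z|\mathcal A)\le kR .
\end{align*}
Averaging the $k$ coordinate couplings gives
\begin{align*}
\E\,{\sf w}(P^{\otimes k},\mu_{\mathcal A},\infty)\le k\,{\sf w}(R).
\end{align*}
On the other hand, fix one codeword and apply Jensen's inequality to the others:
\begin{align*}
\E\psi_{\mu_{\mathcal A}}(\alpha)\ge-\E\ln\Big(\frac1M+e^{-\sum_{j\le k}\ell_\alpha(\mathbf Z_j)}\Big).
\end{align*}
Divided by $k$, the right side tends to $R\wedge\psi_\mu(\alpha)$ by the law of large numbers. Since $\psi_{\mu_{\mathcal A}}\ge0$, Fatou's lemma and \eqref{e_psi} for $(P^{\otimes k},\mu_{\mathcal A})$ finish the proof.
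\end{proof}

\begin{lemma}\label{lem_spread}
Let $S$ be spread and let $G\in\R_+^\Omega$ be jointly distributed with $S$. There is a coupling of $G$ with $X^\circ$ such that $\E\ip{S}{G}\le4L\,\E\ip{X^\circ}{G}$.
\end{lemma}

\begin{proof}
Let $S'$ keep each point of $S$ independently with probability $1/4$. For a finite $T\subset\R_+^\Omega$, put $w:=\E\max_{t\in T}\ip{X^\circ}{t}$. We claim that
\begin{align}
\PP\Big[\max_{t\in T}\ip{S'}{t}>Lw\Big]\le\tfrac12 .
\label{e_median}
\end{align}
We may assume $w>0$. Put $p:=\min_x\pi_x/4$, and replace each $x$ by $n_x:=\lceil\pi_x/(4p)\rceil$ copies. Then $\pi_x/4\le pn_x\le\pi_x/2$. For a set $W$ of copies, define
\begin{align*}
f(W):=\max_{t\in T}\sum_i\max\{t_x\colon x\in\Omega_i\text{ has a copy in }W\},
\end{align*}
with $\max\emptyset=0$. This is a maximum of nonnegative linear forms in $W$.

We have $\E f(W_p)\le w$. To see this, replace $W_p$ by $X^\circ$ one block at a time, as in \cite{mcd}. Fix the other blocks. The value is some number $b$ if the current block is empty, and otherwise it is the maximum of numbers $b_x\ge b$ over the symbols present. It exceeds $u\ge b$ with probability at most $\sum_{x\colon b_x>u}\pi_x/2$ under $W_p$, and with exactly this probability under $X^\circ$.

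Choose a uniform copy of each point of $S'$. The resulting set contains a given $J$ with probability at most $p^{|J|}$, and its $f$-value is $\max_t\ip{S'}{t}$. Lemma~\ref{lem_pp} and the union bound give \eqref{e_median}.

Now apply \eqref{e_median} to $k$ independent copies of $(S,G)$, on $kn$ blocks. Let $T$ consist of the sequences of values of $G$ whose type is within $k^{-1/3}$ of the law of $G$. With probability tending to one, the maximum in \eqref{e_median} is at least $k(\E\ip{S}{G}/4-o(1))$.

Next consider the expected joint type of the $k$ copies of $X^\circ$ and their maximizing sequence. The number $w/k$ is the integral of the inner product against this law. Every limit point of these laws is a coupling of $X^\circ$ and $G$. Letting $k\to\infty$ along a subsequence proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For any coupling with $I(X;Z)\le R$,
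\begin{align}
\E\ip{X-\pi}{Z}\le\ &\E\ip{X-\pi}{Z-F}\nonumber\\
&+\E\ip{X}{F_+}+\E\ip{\pi}{|F|}.
\label{e_split}
\end{align}
Since $X$ is spread, Lemma~\ref{lem_res} gives ${\sf w}(R)\lesssim{\sf r}(R)+{\sf j}(R)$. By Lemma~\ref{lem_rd}, it remains to prove ${\sf j}(R)\lesssim{\sf w}(R)$.

Let $m$ be the maximum of $\E\ip{X^\circ}{F_+}$ subject to $I(X^\circ;Z)\le R$. Given $S$ as in the definition of ${\sf j}(R)$, apply Lemma~\ref{lem_spread} to $G=\E[F_+|S]$, and form the Markov chain $X^\circ-G-Z$. Then $I(X^\circ;Z)\le I(S;Z)\le R$ and $\E\ip{X^\circ}{F_+}=\E\ip{X^\circ}{G}$. Hence ${\sf j}(R)\le4Lm$.

To bound $m$, we need a nearly optimal coupling that puts few points where $F$ is negative. For $\beta>0$, let $Q_\beta$ be the coupling that maximizes $\E\ip{X^\circ}{F_+}-\beta I(X^\circ;Z)$. It is unique and continuous in $\beta$, and its information tends to $0$ as $\beta\to\infty$. If some $Q_\beta$ has information exactly $R$, it attains $m$. Otherwise all $Q_\beta$ are feasible, and their values tend to $m$ as $\beta\to0$. So it suffices to bound the value of a feasible $Q_\beta$.

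This coupling has the Gibbs form \cite{pc}
\begin{align*}
Q_\beta(\xi,z)=\PP[X^\circ=\xi]\,\frac{a(z)e^{\ip{\xi}{F_+(z)}/\beta}}{\sum_{z'}a(z')e^{\ip{\xi}{F_+(z')}/\beta}},\quad a>0 .
\end{align*}
Suppose that $x\in\xi$ and $F(z)_x<0$. Removing $x$ from $\xi$ leaves the numerator unchanged and does not increase the denominator. Also $\PP[X^\circ=\xi]=\pi_x\PP[X^\circ=\xi\setminus\{x\}]$. Thus
\begin{align*}
Q_\beta(\xi,z)\le\pi_xQ_\beta(\xi\setminus\{x\},z).
\end{align*}
Summing over $\xi\ni x$ gives $\PP[x\in X^\circ|Z=z]\le\pi_x$. Hence $\E\ip{X^\circ}{F_-}\le\E\ip{\pi}{F_-}$, and
\begin{align*}
\E\ip{X^\circ}{F_+}&\le\E\ip{X^\circ-\pi/2}{F}+\E\ip{\pi}{|F|}\\
&\le\E\ip{X^\circ-\pi/2}{Z}+C\,{\sf r}(R)
\end{align*}
by Lemma~\ref{lem_res}. The right side is $\lesssim{\sf w}(R)$ by \eqref{e_fill} and Lemma~\ref{lem_rd}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
\begin{proof}
Part 1 follows from Jensen's inequality, with $S=X$.

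For part 2, the maps $v\mapsto\E[X-\pi|V=v]$ arising from couplings form a compact convex set. By separation, it suffices to show that for every function $Z$ of $V$, with law $\mu$,
\begin{align*}
\E\ip{V-\pi}{Z}\lesssim A\,{\sf w}(P,\mu,\infty).
\end{align*}
We may assume that $Z$ is centered. Since $\E V=\pi$, we may also assume that it is not constant. Let $F$ be the residual of an $\infty$-chain, and use \eqref{e_split} with $V$ in place of $X$. As $F$ is a function of $V$,
\begin{align*}
\E\ip{V}{F_+}\le A\,\E\ip{S}{F_+}\le A\,{\sf j}(\infty).
\end{align*}
The other two terms are $\lesssim A\,{\sf r}(\infty)$ by Lemma~\ref{lem_res}. Now apply Theorem~\ref{thm1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In part 1, keeping each point of $Y$ with probability $1/A$ gives a spread set. So $Y$ is $A$-admissible, and the claim follows from \eqref{e_mart} and Jensen's inequality.

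In part 2, discard constant bits, and suppose first that all $p_i\le1/2$. The probability that $\eta=1$ on $J$ and $\eta=0$ on a disjoint set $J'$ is at most
\begin{align*}
\prod_{J}p_i\le\prod_Jp_i\prod_{J'}2(1-p_i).
\end{align*}
Next let $|a_i|\le2$. Separate the positive and negative $a_i$ by the Cauchy--Schwarz inequality. Expand the two exponentials as polynomials with nonnegative coefficients, in $\eta_i$ and in $1-\eta_i$ respectively. This gives
\begin{align*}
\ln\E e^{\sum_ia_i(\eta_i-p_i)}&\le\tfrac12\sum_i\ln\E e^{2a_i(\eta_i^*-p_i)}\\
&\lesssim\sum_i\operatorname{Var}(a_i\eta_i^*).
\end{align*}
Taking $a_i$ to be the difference of the two values of $h$ on block $i$ yields \eqref{e_bern}. So part 1 applies with a universal $A$.

The case where all $p_i>1/2$ is symmetric. In general, split the coordinates into these two groups, halve $c$, and use convexity. By Jensen's inequality, setting a group of coordinates of $\eta^*-\E\eta$ to zero does not increase $\E\Phi$.
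\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}
The following lemma rounds a fractional vector to a spread set, unless the vector fails one of a small number of linear tests.

\begin{lemma}\label{lem_round}
Let $N\ge|\Omega|$ and $K\ge4$. Let $V\in\R_+^\Omega$ be random, with $V(\Omega_i)\le1$ for all $i$, and let $G\in\R_+^\Omega$ be a function of $V$. There are nonrandom families $\mathcal B_1,\dots,\mathcal B_N$ of subsets of $\{x\colon\E V_x>0\}$, with
\begin{align*}
|\mathcal B_j|\le(N+1)^{j-1},\qquad\pi(B)\le j\ \text{ for }B\in\mathcal B_j,
\end{align*}
for which the following holds. Let $\tau(V)$ be the largest $j$ such that $V(B)>Kj/4$ for some $B\in\mathcal B_j$, or $0$ if there is none. Then there are random sets $S_0,S_1,S_2$, each with at most one point per block, such that
\begin{itemize}
\item $|S_0|\le1$ and $\PP[x\in S_0]\le\E V_x$ for all $x$;
\item $S_1$ is spread;
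\item $|S_2|\le\tau(V)$;
\end{itemize}
and
\begin{align}
\ip{V}{G}\le2K\,\E\big[\ip{S_0+S_1+S_2}{G}\,\big|\,V\big].
\label{e_round}
\end{align}
\end{lemma}

\begin{proof}
Lay intervals of lengths $V_x$, labeled by $x$, end to end on $[0,\infty)$ in order of decreasing $G_x$. Label the rest of the half-line by a symbol $*$, with $G_*=0$. Given $V$, let $\xi_1,\dots,\xi_N$ be independent, where $\xi_j$ is the label of a uniform point of the window $[(j-1)K,jK)$.

Let $V^j_x$ be the length labeled $x$ in window $j$. Let $g_j$ be the least value of $G$ on a label of positive length in that window. Put $S_0:=\{\xi_1\}\cap\Omega$. The $g_j$ are nonincreasing and $\ip{V^{j+1}}{G}\le Kg_j$, so
\begin{align}
\ip{V}{G}\le K\,\E[\ip{S_0}{G}|V]+K\sum_jg_j .
\label{e_windows}
\end{align}

Now consider the predictive probabilities, which are not conditioned on $V$:
\begin{align*}
q_j(x)&:=\PP[\xi_j=x\,|\,\xi_1,\dots,\xi_{j-1}],\\
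B_j&:=\{x\in\Omega\colon q_1(x)+\dots+q_j(x)>\pi_x\}.
\end{align*}
The sets $B_j$ increase, and $\pi(B_j)\le j$. Let $\mathcal B_j$ be the family of possible values of $B_j$. Since $B_j$ is determined by $\xi_1,\dots,\xi_{j-1}$, this family has the stated size. Let $C_j$ be the union of the blocks visited by $\xi_1,\dots,\xi_{j-1}$, and put
\begin{align*}
S_1&:=\{\xi_j\colon\xi_j\in\Omega\setminus(B_j\cup C_j)\},\\
S_2&:=\{\xi_j\colon j\le\tau(V),\ \xi_j\in\Omega\setminus C_j\}.
\end{align*}

To see that $S_1$ is spread, define
\begin{align*}
M_j(x):=\pi_x+\sum_{l\le j}1\{x\notin B_l\}\big(1\{\xi_l=x\}-q_l(x)\big).
\end{align*}
By the definition of $B_l$, the subtracted terms add up to at most $\pi_x$. Hence $M_N(x)\ge1\{x\in S_1\}$. For the same reason $m_x:=M_{j-1}(x)-r_x\ge0$, where $r_x:=q_j(x)1\{x\notin B_j\}$. Given $\xi_1,\dots,\xi_{j-1}$, the expectation of $\prod_{x\in J}M_j(x)$ is
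\begin{align*}
\prod_{x\in J}m_x+\sum_{x\in J}r_x\prod_{y\in J\setminus\{x\}}m_y\le\prod_{x\in J}(m_x+r_x).
\end{align*}
So the product is a supermartingale, and $\PP[J\subseteq S_1]\le\prod_{x\in J}\pi_x$.

Call $j$ \emph{lost} if $\xi_j\in C_j$, or if $j>\tau(V)$ and $\xi_j\in B_j$. Given $V$ and the past, this has probability at most
\begin{align*}
\big(V^j(C_j)+1\{j>\tau(V)\}V^j(B_j)\big)/K .
\end{align*}
For every $k\le N$, the sum of these bounds over $j\le k$ is at most
\begin{align*}
\frac{V(C_k)+1\{k>\tau(V)\}V(B_k)}{K}\le\frac kK+\frac k4\le\frac k2 .
\end{align*}
Given $V$, the expected number of indices $j\le k$ that are not lost is thus at least $k/2$. Each such index either has $g_j=0$ or supplies its own point of $S_1\cup S_2$, of weight at least $g_j$. Summation by parts gives
\begin{align*}
\E[\ip{S_1+S_2}{G}|V]\ge\tfrac12\sum_jg_j .
\end{align*}
With \eqref{e_windows}, this proves \eqref{e_round}.
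\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By \eqref{e_lap}, $V-\pi$ is $1$-Bernstein, and so $\E V=\pi$. Fix a function $G\ge0$ of $V$, and apply Lemma~\ref{lem_round} with $K=80\kappa(N)$. The set $S_0$ is spread. For $B\in\mathcal B_j$ and $\lambda\ge0$, \eqref{e_lap} gives $\ln\E e^{\lambda V(B)}\le(e^\lambda-1)j$. By Lemma~\ref{lem_cher},
\begin{align*}
\PP[\tau(V)\ge j]\le\sum_{l\ge j}(N+1)^{l-1}N^{-10l}\le N^{-j}.
\end{align*}
Since $\pi_x\ge1/N$, the set $S_2$ is spread too. The uniform mixture $S$ of the three sets is therefore spread, and $\E\ip{V}{G}\le6K\,\E\ip{S}{G}$.

The maps $v\mapsto\E[S|V=v]$, with $S$ spread, form a compact convex set that is closed downward in the nonnegative orthant. Since $G\ge0$ was arbitrary, this set contains $v\mapsto v/(6K)$. So $V$ is $6K$-admissible, and Theorem~\ref{thm2} applies.

For optimality, use Lemma~\ref{lem_ex} with the largest $m$ such that $m^{2m-1}\le N$. Then $m\asymp\kappa(N)$. Put $V:=(Y+\pi)/2$. By \eqref{e_finner} and $\E e^{\ip{h}{X-\pi}}\ge1$, this $V$ satisfies \eqref{e_lap}. The convex function $\Phi(v):=\max_{t\in T}\ip{t}{v}$ satisfies
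\begin{align*}
\Phi(V-\pi)=\frac{m(1-p)}2\ge\frac m4,\qquad\E\Phi(X-\pi)\le3 .
\end{align*}
So $\E[X-\pi|V]=\lambda(V-\pi)$ forces $\lambda\le12/m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm4}}
\begin{proof}[Proof of the lower bound]
Take $T$, $p$ and $Y$ from Lemma~\ref{lem_ex}, with the largest $m$ such that $m^{2m-1}\le n$. Pad the vectors with zeros to length $n$. Then ${\sf e}(T)\le3$.

Suppose that $T'$ and $u$ satisfy \eqref{e_hull}. Put $v:=11u$ and $\theta_s:=\PP[\ip{s}{\delta}>v]$. By Markov's inequality, $\sum_s\theta_s\le1/10$. We claim that
\begin{align}
\PP[\ip{s}{Y}>6v]\le5\theta_s\quad\text{for all }s\in T'.
\label{e_tail}
\end{align}
Granting this, some value $t\in T$ of $Y$ has $\ip{s}{t}\le6v$ for every $s\in T'$. Since $T\preceq T'$, we get $m=\ip{t}{t}\le66u$. Thus ${\sf u}(T)\ge m/66\gtrsim\kappa(n)$.

To prove \eqref{e_tail}, fix $\theta\in(\theta_s,1/2)$. Let $B:=\{x\colon s_x>v\}$. Then $1-(1-p)^{|B|}\le\theta$, so $Y$ meets $B$ with probability at most $p|B|\le2\theta$.

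Let $s'$ be $s$ with the coordinates in $B$ set to zero. We use the Hoffmann-J{\o}rgensen argument. Add the terms of $\ip{s'}{\delta}$ one at a time, restarting whenever the running sum exceeds $v$. Each run contributes at most $2v$, and is completed with conditional probability at most $\theta$. Hence $\PP[\ip{s'}{\delta}>2jv]\le\theta^j$ for all $j\ge0$. If $e^{2\lambda v}=1/(2\theta)$, then
\begin{align*}
\E e^{\lambda\ip{s'}{\delta}}\le\sum_{j\ge0}\theta^j(2\theta)^{-j-1}=\frac1\theta .
\end{align*}
By \eqref{e_finner} and \eqref{e_sel}, $\E e^{\lambda\ip{s'}{Y}/2}\le\theta^{-1/2}$. Therefore
\begin{align*}
\PP[\ip{s'}{Y}>6v]\le\theta^{-1/2}(2\theta)^{3/2}\le3\theta .
\end{align*}
Letting $\theta\downarrow\theta_s$ proves \eqref{e_tail}.
\end{proof}

\begin{proof}[Proof of the upper bound]
Let $w:={\sf e}(T)>0$. We first remove the large coordinates. Put $a_i:=\max_{t\in T}t_i$ and $J:=\{i\colon a_i>2w\}$. Markov's inequality gives $(1-p)^{|J|}\ge1/2$. Considering the events that exactly one index of $J$ is selected, we get $p\sum_{i\in J}a_i\le2w$. Let $T_0$ be $T$ with the coordinates in $J$ set to zero. For $y\ge0$, write $\|y\|:=\max_{t\in T_0}\ip{t}{y}$.

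View $\delta$ as a sample from $n$ blocks of two symbols, and place vectors of $\R^n$ on the symbols ``$1$''. Put $N:=2n$ and $K:=80\kappa(N)$. Call a point $y$ of the grid $\{0,\frac1n,\dots,1\}^n$ \emph{heavy} if $\|y\|\ge4K(1+4L)w$.

Let $V$ be uniform on a nonempty set of heavy points, and let $G\in T_0$ attain $\|V\|$. Apply Lemma~\ref{lem_round}. On the event $\tau(V)=0$, the set $S_2$ is empty. Since $\ip{S_0}{G}\le2w$, \eqref{e_round} gives $\E[\ip{S_1}{G}|V]\ge8Lw$ on this event. But $\E\ip{S_1}{G}\le4Lw$ by Lemma~\ref{lem_spread}. So at least half of the points have $\tau>0$.

Start with all heavy points, discard those with $\tau>0$, and repeat. This ends after at most $n\log_2(n+1)+1\le N^2$ rounds. Pooling the rounds gives families $\mathcal B_j$ of at most $N^{2j}$ sets $B\subseteq[n]$, each with $p|B|\le j$. Every heavy point satisfies $y(B)>Kj/4$ for some $j$ and some $B\in\mathcal B_j$.

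Suppose that $y\in[0,1]^n$ satisfies none of these inequalities. Rounding $y$ down to the grid gives a point that is not heavy, and changes $\|y\|$ by at most $2w$. Hence $\|y\|\le M:=4K(1+4L)w+2w$. Define
\begin{align*}
T_1:=\{Me_i\colon i\le n\}\cup\Big\{\frac{4M}{Kj}1_B\colon j\le N,\ B\in\mathcal B_j\Big\}.
\end{align*}
By homogeneity, $\|y\|\le\max_{s\in T_1}\ip{s}{y}$ for all $y\ge0$. By separation, $T_0\preceq T_1$. The vectors $Me_i$ contribute nothing to the next sum, so Lemma~\ref{lem_cher} gives
\begin{align*}
\sum_{s\in T_1}\E\big(\ip{s}{\delta}-M\big)_+\le\sum_{j\ge1}N^{2j}\cdot MN\cdot N^{-10j}\le M .
\end{align*}
The set $T':=2T_1\cup\{2a1_J\}$ now satisfies \eqref{e_hull} with $u=4M\lesssim\kappa(n)w$.
\end{proof}

\section{Auxiliary Lemmas}
\begin{lemma}\label{lem_cher}
Let $N\ge16$, $K=80\kappa(N)$ and $j\ge1$. If $\ln\E e^{\lambda\zeta}\le(e^\lambda-1)j$ for all $\lambda\ge0$, then $\PP[\zeta>Kj/4]\le N^{-10j}$.
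\end{lemma}

\begin{proof}
Taking $e^\lambda=K/4$ bounds the probability by $(4e/K)^{Kj/4}$. It remains to note that $\ln(K/(4e))\ge\ln\kappa(N)\ge\frac12\ln\ln N$.
\end{proof}

Both lower bounds come from the rows of a random symmetric array. These rows obey the Chernoff bounds of independent rows up to a factor $2$. However, only a few independent rows fit into one symmetric array.

\begin{lemma}\label{lem_ex}
Let $m\ge2$, $q:=m^2$ and $p:=q^{-(m-1)}$. For $i\le m$, let $\Omega_i$ be a copy of $[q]^{[m]\setminus\{i\}}$ with the uniform law, so that $|\Omega|=m^{2m-1}$ and $\pi_x=p$. The $m$ rows of a symmetric array $(y_{ij})_{i\ne j}$ with entries in $[q]$ form a subset of $\Omega$. Let $T$ be the family of these subsets, and let $Y$ be uniform on $T$. Let $\delta\in\{0,1\}^\Omega$ have independent coordinates of mean $p$. Then
\begin{align*}
\E\max_{t\in T}\ip{t}{X}\le3,\qquad\E\max_{t\in T}\ip{t}{\delta}\le3,
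\end{align*}
and
\begin{align}
\E e^{\ip{h}{Y}/2}&\le\big(\E e^{\ip{h}{X}}\big)^{1/2}&&\text{for all }h,
\label{e_finner}\\
\E e^{\ip{h}{X}}&\le\E e^{\ip{h}{\delta}}&&\text{for all }h\ge0 .
\label{e_sel}
\end{align}
\end{lemma}

\begin{proof}
Rows from $j$ distinct blocks lie in a common member of $T$ exactly when $\binom j2$ disjoint pairs of entries agree. In either $X$ or $\delta$, the expected number of such $j$-sets is
\begin{align*}
\binom mjq^{-\binom j2}\le m^{-j(j-2)}.
\end{align*}
Both expected maxima are therefore at most $2+\sum_{j\ge3}m^{-j(j-2)}\le3$.

The entries $y_{ij}$ with $i<j$ are independent, and each appears in exactly two rows. Finner's inequality \cite{finner} then states that $\E\prod_if_i(Y_i)\le\prod_i(\E f_i(Y_i)^2)^{1/2}$ for all $f_i\ge0$. Each row $Y_i$ is uniform, so this gives \eqref{e_finner}.

Finally, for $h\ge0$,
\begin{align*}
\E e^{h_{X_i}}=1+p\sum_{x\in\Omega_i}(e^{h_x}-1)\le\prod_{x\in\Omega_i}\big(1+p(e^{h_x}-1)\big).
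\end{align*}
Multiplying over $i$ gives \eqref{e_sel}.
\end{proof}

\end{document}
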